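\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\HFred}{\mathit{HF}_{\mathrm{red}}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sign}{\operatorname{sign}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Large Seifert fibered surgeries and the knot genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which knots in $S^3$ have a small Seifert fibered surgery whose slope is large compared to the genus. If $K$ is non-trivial and $S^3_r(K)$ is small Seifert with $|r|>4g(K)-1$, then $K$ is a torus knot. The bound is sharp, and it proves Teragaito's conjecture $|r|\le 4g(K)$ for every exceptional surgery that is not toroidal. The proof uses lattice homology to identify the surgered manifold, and twisted Reidemeister torsion to identify the image of the meridian in a triangle group.
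\end{abstract}

\maketitle

\section{Introduction}

Let $S^3_r(K)$ be the manifold obtained by Dehn surgery of slope $r\in\Q$ on a knot $K\subset S^3$ of genus $g=g(K)$. When $K$ is hyperbolic, only finitely many of these manifolds fail to be hyperbolic. Each such exceptional surgery is reducible, toroidal, or \emph{small Seifert}, meaning Seifert fibered over $S^2$ with at most three singular fibers. Teragaito conjectured that every exceptional slope satisfies $|r|\le 4g$ (see \cite{Ter03,Ich25}). We will be concerned with the small Seifert case.

The conjecture has been studied one type of manifold at a time. Reducing slopes satisfy $|r|\le 2g-1$ by Matignon and Sayari \cite{MS03}, and Klein bottle slopes satisfy $|r|\le 4g$ by Ichihara and Teragaito \cite{IT03}. For lens spaces, Goda and Teragaito \cite{GT00} predicted $|r|\le 4g-1$. Rasmussen \cite{Ras04} proved $|r|\le 4g+3$, and Baker \cite{Bak06} showed that only Berge knots occur when $|r|\ge 4g-1$. Ni \cite{Ni20} proved the conjecture for fibered knots with right-veering monodromy, which covers all L-space surgeries, and he excluded $r=4g$ for small Seifert L-spaces. DeYeso \cite{DeY20} examined the borderline slope $8$ in genus two. He showed that if the result is the union of a knot exterior and the twisted $I$-bundle over the Klein bottle, then it is small Seifert and $K=T(2,5)$.

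A small Seifert rational homology sphere contains no essential surface and need not be an L-space, so these arguments do not reach the general case. The best bound we know of there is Ichihara's $|r|\le 3\cdot 2^{7/4}g\approx 10.09\,g$, which comes from cusp geometry \cite{Ich01}. Boyer, Gordon, and Zhang settled genus one \cite{BGZ14}, and Ichihara proved the conjecture for slopes of denominator at least three \cite{Ich25}. We prove

\begin{theorem}\label{thm:main}
Let $K\subset S^3$ be a non-trivial knot. If $S^3_r(K)$ is small Seifert and $|r|>4g(K)-1$, then $K$ is a torus knot.
\end{theorem}

Together with \cite{MS03} and geometrization, this gives the following.

\begin{corollary}\label{cor:main}
If $K$ is hyperbolic and $S^3_r(K)$ is neither hyperbolic nor toroidal, then $|r|\le 4g(K)-1$.
\end{corollary}

The bound is attained by $3$-surgery on the figure-eight knot. It is also attained in every genus $g\ge5$, since for $n\ge3$ the hyperbolic pretzel knot $P(-2,3,2n+1)$ has genus $n+2$ and a small Seifert surgery of slope $4n+7$ \cite{BH96}.

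We start from the observation, used in \cite{DeY20} for $g=2$, that an integral surgery of slope $p\ge 4g$ has no reduced Floer homology in more than half of its $\mathrm{spin}^c$ structures. We compare this with the description of the Floer homology of Seifert manifolds by Ozsv\'ath--Szab\'o and N\'emethi \cite{OS03,Nem05}, and with lattice embeddings in the manner of Greene \cite{Gre15} and Owens--Strle \cite{OwS12a,OwS12b}. One possibility survives: $K$ is fibered and shares its $p$-surgery with a negative torus knot of the same genus. Here we use the inequality $p\ge4g$ a second time. A twisted Alexander polynomial of rank two has only $4g-1$ coefficients, and this forces the Reidemeister torsion of the surgered manifold to determine the trace of the meridian. Torsion has been applied to Seifert surgeries before by Kadokami \cite{Kad07} and Kitayama \cite{Kit09}.

\section*{Organization}

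Mirroring allows us to take all slopes positive. Floer homology has coefficients in $\F=\F_2$.

Section \ref{sec:background} collects what we need about laminations, large surgeries, and lattice homology. Section \ref{sec:top} constrains the Seifert invariants and the top coefficient of the Alexander polynomial. Section \ref{sec:orient} treats the two orientations of the Seifert manifold and identifies it as a surgery on a torus knot. Section \ref{sec:torsion} studies the monodromy of $K$ and completes the proof. Section \ref{sec:toroidal} comments on toroidal surgeries.

\section{Background Material}\label{sec:background}

\subsection{Essential laminations}

By a theorem of Gabai and Mosher, the exterior of a hyperbolic knot contains a very full essential lamination \cite[Theorems 6.47 and 6.48]{Cal07}. For a fibered knot one may take the suspended stable lamination of the monodromy, and only this case is needed for integral slopes. The lamination has a degeneracy locus $d$, which is a multicurve on the peripheral torus. We use the following facts; see also \cite[Section 2.1]{Ni20}.

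\begin{enumerate}
\item[(L1)] Either $d$ is a multiple of the meridian, or it is a single curve of integral slope $m$ with $|m|\le 4g-2$ \cite[Theorem 8.8]{Gab97}. The stable lamination of a right-veering monodromy is of the second kind \cite{HKM07}.
\item[(L2)] If $k=\Delta(d,r)\ge2$, the lamination is essential in $S^3_r(K)$. The complementary region containing the dual knot is then an ideal $k$-gon bundle over the circle, with one boundary annulus for each component of $d$ \cite{GO89}. If $k\ge3$, then $S^3_r(K)$ is not Seifert fibered \cite{Wu98}.
\item[(L3)] An essential lamination in a small Seifert rational homology sphere is isotopic to one transverse to the fibers \cite{Bri93,Bri98}.
\end{enumerate}

\begin{proposition}\label{prop:lam}
Suppose that $K$ is hyperbolic, $S^3_r(K)$ is small Seifert, and $r>4g-1$. Then $r$ is an integer, and $K$ is not a fibered knot with right-veering monodromy.
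\end{proposition}

\begin{proof}
We have $\Delta(d,r)\le2$ by (L2). Suppose that $d$ is a single curve and $\Delta(d,r)=2$. The monodromy of the bigon bundle then exchanges the two sides of the bigon, so the lamination is not transversely orientable. This contradicts (L3), since the Seifert fibers can be coherently oriented. Hence $\Delta(d,r)\le1$ whenever $d$ is a single curve. Since $r>4g-1$, it follows from (L1) that $d$ is meridional, and then that $r$ is an integer.
\end{proof}

\subsection{Large surgeries}

Let $Y=S^3_p(K)$ with $p\ge 4g>0$. We label the $\mathrm{spin}^c$ structures of $Y$ by $s\in\Z/p$ as in \cite{OS08}, so that conjugation is $s\mapsto -s$ and the meridian acts by $s\mapsto s+1$. Put $R_s=\dim\HFred(Y,s)$. Write $\Delta_K=\sum \alpha_jz^j$ for the symmetrized Alexander polynomial, and $t_s=\sum_{j\ge1}j\alpha_{|s|+j}$ for its torsion coefficients. Thus $t_{g-1}=\alpha_g$.

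The large surgery theorem \cite{OS04a} identifies $\mathit{HF}^+(Y,s)$ with $H_*(A_s^+)$ for $|s|\le p/2$. In particular $R_s=0$ for $g\le s\le p-g$. There is a non-increasing sequence of integers $V_s\ge0$ such that, for $0\le s\le p/2$,
\begin{equation}\label{eq:d}
d(Y,s)=\frac{(p-2s)^2-p}{4p}-2V_s,\qquad t_s=V_s+\chi(\HFred(Y,s));
\end{equation}
see \cite{NW15,OS04c}. By \cite[Theorem 2.3]{Ras04},
\begin{equation}\label{eq:ras}
V_s\le\lceil (g-s)/2\rceil \quad\text{for }0\le s\le g.
\end{equation}
The map $v\colon A^+_{g-1}\to B^+$ is onto in homology, and its kernel $C\{i<0,\ j\ge g-1\}$ has homology $\HFK(K,g)$. Hence
\begin{equation}\label{eq:hfk}
\dim\HFK(K,g)=V_{g-1}+R_{g-1}.
\end{equation}
This dimension is positive \cite{OS04b}, and it equals one exactly when $K$ is fibered \cite{Ghi08,Ni07}.

\begin{proposition}\label{prop:veer}
If $R_{g-1}=0$, then $K$ is fibered with right-veering monodromy.
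\end{proposition}

\begin{proof}
By \eqref{eq:ras} and \eqref{eq:hfk}, $K$ is fibered. The injection $\HFK(K,g)\to H_*(A^+_{g-1})$ factors through $H_*(\widehat A_{g-1})\cong\F$, and so maps onto this group. The quotient complex $C\{i=0,\ j\le g-1\}$ is therefore acyclic, and $\tau(K)=g$. The open book of $K$ then supports the tight contact structure \cite{Hed10}, so it is right-veering \cite{HKM07}.
\end{proof}

\subsection{Seifert manifolds and lattice homology}\label{subsec:lattice}

Let $Z$ be a Seifert rational homology sphere over $S^2$ with three singular fibers, oriented as the boundary of its negative definite star-shaped plumbing $X$. Let $\Lambda$ be the intersection lattice of $X$ with its sign reversed. It is positive definite, of rank $n$ say. The vertices of the graph form a basis in which adjacent vertices pair to $-1$, and we write $v^*\in\Lambda^*$ for the dual basis. The central vertex $v_c$ has norm $e\ge1$. All other vertices have norm at least $2$, and the $i$th leg has continued fraction $a_i/b_i>1$. We set $\beta_i=b_i/a_i$.

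Let $P$ be the quotient of $\Lambda^*$ by the span of the non-central vertices. Then
\[
P=\langle h,x_1,x_2,x_3\mid a_1x_1=a_2x_2=a_3x_3=h\rangle,
\]
where $h$ is the image of $v_c^*$ and $x_i$ is the image of the dual of the $i$th leaf. Reading outward along the $i$th leg, the dual vertices map to strictly decreasing positive multiples of $x_i$, beginning with $b_ix_i$. The image of $v_c$ is $L=eh-\sum b_ix_i$, and $H_1(Z)\cong P/\Z L$. Define $\deg\colon P\to\Q$ by $\deg h=1$, and put
\[
\ell=\deg L>0,\qquad \kappa=h-x_1-x_2-x_3,\qquad p=|H_1(Z)|=a_1a_2a_3\ell .
\]
For $y\in\Lambda^*$ we have $y\cdot v_c^*=(\deg y)/\ell$.

Each $E\in P$ is uniquely $e_0h+\sum e_ix_i$ with $0\le e_i<a_i$ for $i=1,2,3$, and we set $\chi(E)=e_0+1$. Call $E$ \emph{effective} if it is a non-negative combination of the $x_i$, or equivalently if $\chi(E)>0$. Note that $\chi(\kappa-E)=-\chi(E)$. The elements with $e_i=0$ form a subgroup $P_i$, generated by the other two $x_j$. Since $a_i$ and $b_i$ are coprime, $P_i$ maps onto $P/\Z L$ with kernel $\Z a_iL$.

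The $\mathrm{spin}^c$ structures of $Z$ are the classes modulo $2\Lambda$ of characteristic vectors in $\Lambda^*$. The characteristic vector $c_0$ defined by $c_0\cdot v=|v|^2-2$ maps to $\kappa+L$. We assign to $E\in P$ the $\mathrm{spin}^c$ structure of $c_0-2y$, where $y$ is any lift of $E$, and define
\[
\tau(E)=\min_{y\mapsto E}\frac{|c_0-2y|^2-n}{8}.
\]
The space $\Lambda\otimes\R$ is the orthogonal sum of $\R v_c^*$ and the spans of the legs, and the minimum can be taken one leg at a time. Using also the symmetry $c\mapsto-c$, we get
\begin{equation}\label{eq:tau}
\tau(E)=\frac{(2\deg E-\deg\kappa-\ell)^2}{8\ell}+\sum_{i=1}^3\phi_i(e_i),\qquad \tau(\kappa+L-E)=\tau(E)
\end{equation}
for certain functions $\phi_i$.

A \emph{move} replaces a characteristic vector $c$ by $c\pm2v$ for a vertex $v$. A set of characteristic vectors is \emph{connected} if any two of its members are joined by moves within the set.

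\begin{theorem}[{\cite{OS03}, \cite[Sections 4, 9, 11]{Nem05}}]\label{thm:nemethi}
Let $\s$ be the $\mathrm{spin}^c$ structure of $E\in P$.
\begin{enumerate}
\item[(a)] $\mathit{HF}^+(-Z,\s)$ is supported in even degrees, and $d(Z,\s)=-2\min_k\tau(E+kL)$.
\item[(b)] $\HFred(Z,\s)=0$ if and only if, for every $N$, the set of characteristic vectors in $\s$ of norm at most $N$ is connected.
\item[(c)] $\mathit{HF}^+(-Z,\s)$ is the module of the graded root of the sequence $\tau(E+kL)$, $k\in\Z$. Moreover $\tau(E+L)-\tau(E)=\chi(E)$.
\end{enumerate}
\end{theorem}

By (c), $\HFred(Z,\s)\ne0$ exactly when the sequence rises and later falls. This happens exactly when $\s$ is represented by an effective $E$ for which $\kappa-E-kL$ is effective for some $k\ge1$. Now define
\[
f(\s)=-\tfrac12d(Z,\s)-\dim\HFred(Z,\s).
\]
With $\chi^\pm=\max(\pm\chi,0)$, the rank formula for graded roots \cite[Corollary 3.7]{Nem05} reads
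\begin{equation}\label{eq:f}
f(E)=\tau(E)-\sum_{k\ge0}\chi^-(E+kL)-\sum_{k<0}\chi^+(E+kL).
\end{equation}
We write $\nabla_xf(E)=f(E)-f(E-x)$. For $\{i,j,k\}=\{1,2,3\}$ we put
\[
\Phi_i=a_ja_k-a_j-a_k .
\]

\begin{proposition}\label{prop:diff}
For $\{i,j,k\}=\{1,2,3\}$ the following hold.
\begin{enumerate}
\item[(a)] $\nabla_{x_i}\nabla_{x_j}f(E)=a_k/p-\#\{m: 0\le m<a_k,\ mx_k\equiv E \bmod L\}$.
\item[(b)] $|\nabla_{x_i}f|\le \frac12+\frac{\Phi_i}{2p}$, and $\nabla_{x_i}f(0)+\frac12+\frac{\Phi_i}{2p}$ is an integer.
\end{enumerate}
\end{proposition}

\begin{proof}
The function $\nabla_{x_i}\chi$ is the indicator of $P_i$, and $\nabla_{x_i}\chi^+$ is the indicator of the effective elements of $P_i$. So $\nabla_{x_j}\nabla_{x_i}\chi^+$ and $\nabla_{x_j}\nabla_{x_i}\chi^-$ both equal the indicator of $\{mx_k:0\le m<a_k\}$. By \eqref{eq:tau} we have $\nabla_{x_i}\nabla_{x_j}\tau=1/(a_ia_j\ell)=a_k/p$, and (a) follows from \eqref{eq:f}.

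By \eqref{eq:tau} there is a constant $\gamma$ with $\nabla_{x_i}\tau(E)=\gamma+\deg E/(a_i\ell)$ on $P_i$. For $E\in P_i$, the symmetry of $\tau$ gives
\[
\nabla_{x_i}\tau(\kappa+x_i-E)=-\nabla_{x_i}\tau(E+L)=-\nabla_{x_i}\tau(E)-1 .
\]
Since $\deg(\kappa+x_i)/(a_i\ell)=\Phi_i/p$, we find $\gamma=-\frac12-\frac{\Phi_i}{2p}$. Every class modulo $L$ has a representative $E\in P_i$ with $0\le\deg E<a_i\ell$, and for this representative
\[
\nabla_{x_i}f(E)=\gamma+\frac{\deg E}{a_i\ell}+\#\{m\ge0:E+ma_iL\text{ is not effective}\}.
\]
This proves the lower bound and the integrality in (b). The upper bound follows because $f$ is invariant under conjugation.
\end{proof}

\subsection{Definite lattices}

We need two results on lattices. The first extends a theorem of Elkies.

\begin{theorem}[{\cite[Theorem 1]{OwS12a}}]\label{thm:os}
Consider a positive definite integral lattice of rank $n$ and determinant $\delta$. Suppose that every characteristic vector in its dual has norm at least $n-1$ if $\delta$ is even, and at least $n-1+1/\delta$ if $\delta$ is odd. Then the lattice is $\langle\delta\rangle\oplus\Z^{n-1}$.
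\end{theorem}

\begin{theorem}[{\cite[Theorem 6]{IM20}}]\label{thm:im}
Suppose that $\Lambda$ embeds in some $\Z^N$, and that a unit vector pairs non-trivially with the first vertices of two distinct legs $i$ and $j$. Then $\beta_i+\beta_j\le1$.
\end{theorem}

\section{Large slopes and torsion coefficients}\label{sec:top}

Until Subsection \ref{subsec:proof}, we assume that
\begin{equation}\tag{$*$}\label{hyp}
g\ge2,\qquad p\ge4g,\qquad Y=S^3_p(K)\text{ is small Seifert},\qquad R_{g-1}\ne0 .
\end{equation}
Since $Y$ is not an L-space, it has three singular fibers. Let $\epsilon=-1$ if $Y=Z$ and $\epsilon=+1$ if $Y=-Z$, with $Z$ as in Subsection \ref{subsec:lattice}. Theorem \ref{thm:main} will follow from three lemmas:
\begin{itemize}
\item The sign $\epsilon$ determines $V_{g-1}$ (Lemma \ref{lem:top}).
\item $K$ is fibered, and $Y$ is $p$-surgery on a negative torus knot of genus $g$ (Lemma \ref{lem:torus}).
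\item The monodromy of $K$ is not pseudo-Anosov (Lemma \ref{lem:mono}).
\end{itemize}

\subsection{Boxes}

The two descriptions of $\mathrm{Spin}^c(Y)$ determine an isomorphism $P/\Z L\to\Z/p$, written $E\mapsto[E]$, and an element $s_0$ such that $E$ has label $s_0+[E]$. Conjugation gives $s_0+[\kappa]=-s_0$. Let $\xi_i\in[0,p/2]$ be the integer with $[x_i]=\pm\xi_i$.

As in \cite{OS04c}, Theorem \ref{thm:nemethi}(a) and \eqref{eq:d} give
\begin{equation}\label{eq:parity}
t_s=V_s+\epsilon R_s\qquad(0\le s\le p/2).
\end{equation}
Regard $f$ as a $p$-periodic function of the label. Then
\begin{equation}\label{eq:G}
\epsilon f(s)=\frac{(2s+p)^2-p}{8p}-G(s),
\end{equation}
where $G\colon\Z\to\Z$ satisfies $G(s)=\max(s,0)+t_s$ for $|s|\le p-g$. In particular, $G$ vanishes on $[g-p,-g]$ and $G(1-g)=t_{g-1}$.

\begin{definition}
A \emph{box} is an expression $\kappa-kL=n_1x_1+n_2x_2+n_3x_3$ with $k\ge1$ and all $n_i\ge0$. Its labels are those of the elements $\sum m_ix_i$ with $0\le m_i\le n_i$.
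\end{definition}

By the remark after Theorem \ref{thm:nemethi}, $R_s\ne0$ exactly when $s$ is a label of some box.

\begin{proposition}\label{prop:box}
Every box satisfies $\sum n_i\xi_i\le 2g-2$, and every $\xi_i$ is positive.
\end{proposition}

\begin{proof}
Represent the labels of a box by integers in $[1-g,g-1]$. Two such integers differ by less than $p/2$. So raising $m_i$ by one changes the representative by exactly $\pm\xi_i$, with a sign depending only on $i$. Comparing two suitable opposite corners gives the inequality.

Suppose that $\xi_3=0$, say. Any two of the $[x_i]$ generate $\Z/p$, so $[x_1]$ and $[x_2]$ are both generators. View periodic functions as elements of $\Q[z]/(z^p-1)$, so that $\nabla_1\nabla_1G=z\Delta_K$. Proposition \ref{prop:diff}(a) and \eqref{eq:G} give
\[
(1-z^{[x_1]})(1-z^{[x_2]})\,z\Delta_K=\epsilon a_3z^{s_0}(1-z)^2 .
\]
Hence $a_3$ divides $(1-z)^2\Delta_K$ in $\Z[z]/(z^p-1)$. This polynomial has span at most $2g+2<p$, so $a_3$ divides it in $\Z[z^{\pm1}]$. That contradicts $\Delta_K(1)=1$.
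\end{proof}

\subsection{Diagonal embeddings}

Let $W$ be the trace of the surgery. When $\epsilon=-1$, we follow \cite{Gre15} and apply Donaldson's theorem \cite{Don83} to the simply connected definite manifold $X\cup-W$. This gives
\[
\Lambda=\sigma^\perp\subset\Z^{n+1},\qquad |\sigma|^2=p,\qquad\sigma_i\ge0 .
\]
Orthogonal projection identifies the characteristic vectors $c\in\Z^{n+1}$ satisfying $c\cdot\sigma=p-2s$ with those of $\Lambda$ having label $s$. By \eqref{eq:d} and Theorem \ref{thm:nemethi}(a),
\begin{equation}\label{eq:cm}
\min\{|c|^2:c\cdot\sigma=p-2s\}=n+1+8V_s\qquad(0\le s\le p/2).
\end{equation}
When $\epsilon=+1$ the closed manifold is indefinite, but the hypothesis $p\ge4g$ still produces an embedding.

\begin{proposition}\label{prop:embed}
Suppose that $\epsilon=+1$. Then $\Lambda$ embeds in some $\Z^N$. If $V_{g-1}=0$, then every $V_s$ vanishes and $\Lambda\cong\langle p\rangle\oplus\Z^{n-1}$.
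\end{proposition}

\begin{proof}
The intersection lattice $U$ of $X\cup W$ is unimodular. It contains a primitive class $C$ with $C^2=p$ and $C^\perp=-\Lambda$. By \eqref{eq:d} and Theorem \ref{thm:nemethi}(a), the maximum of $(c^2-\sign U)/8$ over characteristic vectors with $c\cdot C=p-2s$ is $V_s$, for $0\le s\le p/2$.

Replace $(U,C)$ by $(U\oplus\Z w,\ C-w)$ with $w^2=-1$. This lowers $C^2$ by one and replaces $V_s$ by $\max(V_s,V_{s+1})=V_s$. After $p-4g$ such steps we have $C^2=4g$. Then $\Lambda_1=-C^\perp$ is a positive definite lattice containing $\Lambda$, of rank $n_1$ say. For $0\le s\le 2g$, its characteristic vectors with label $\pm s$ have least norm
\begin{equation}\label{eq:least}
n_1-1+(2g-s)^2/g-8V_s .
\end{equation}

The projections of the classes $y\in U$ with $2g\mid y\cdot C$ form an integral lattice $\Lambda_2$. It contains $\Lambda_1$ with index two and has determinant $g$. If $y\cdot C=2g$ and $c$ has label $s$, their projections satisfy $\bar c\cdot\bar y-\bar y\cdot\bar y\equiv s-g \pmod 2$. So the characteristic vectors of $\Lambda_2$ are those of $\Lambda_1$ with $s\equiv g\pmod2$. For such $s$, the quantity \eqref{eq:least} is at least $n_1-1+s^2/g$ when $s\le g$, by \eqref{eq:ras}. It equals $n_1-1+(2g-s)^2/g$ when $s\ge g$. Theorem \ref{thm:os} now gives $\Lambda_2\cong\langle g\rangle\oplus\Z^{n_1-1}$, and so $\Lambda$ embeds in some $\Z^N$.

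Assume $V_{g-1}=0$, and let $j$ be the number of basis vectors of $\Z^{n_1-1}$ outside $\Lambda_1$. Let $c$ be a characteristic vector of $\Lambda_1$ with label $g-1$. It pairs evenly with these $j$ vectors and oddly with the other basis vectors of $\Z^{n_1-1}$. The least norm in $c+2\Lambda_2$ is therefore $n_1-1-j+m^2/g$ for some integer $0\le m\le g$. This coset consists of the vectors with labels $g-1$ and $-g-1$, so \eqref{eq:least} gives
\[
m^2=(g-1)^2+jg .
\]
If $j>0$, then $m=g$ and $jg=2g-1$, which is impossible for $g\ge2$. Thus $j=0$ and $\Lambda_1\cong\langle4g\rangle\oplus\Z^{n_1-1}$. The least norms for this lattice are, as a multiset, those given by \eqref{eq:least} with all $V_s=0$. Summing over the labels shows that every $V_s$ vanishes. Theorem \ref{thm:os} then applies to $\Lambda$ itself.
\end{proof}

\begin{corollary}\label{cor:e}
For either sign $\epsilon$, we have $e=1$. In particular, $\kappa-L=\sum(b_i-1)x_i$ is a box.
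\end{corollary}

\begin{proof}
A box exists, so $\chi(kL)<0$ for some $k\ge1$. This says $\sum\lceil k\beta_i\rceil\ge ke+2$. Each summand is at most $k$, so $e\le2$. If $e=2$, any two summands add up to at least $k+2$, whence $\beta_i+\beta_j>1$ for all $i\ne j$. But in $\Z^N$ the vector $v_c$ is then a sum of two unit vectors, and one of these pairs non-trivially with two neighbors of $v_c$. This contradicts Theorem \ref{thm:im}.
\end{proof}

\subsection{The top torsion coefficient}

\begin{lemma}\label{lem:top}
If $\epsilon=-1$, then $V_{g-1}=1$ and $t_{g-1}=0$. If $\epsilon=+1$, then $V_{g-1}=0$.
\end{lemma}

\begin{proof}
Write $t=t_{g-1}$. We know that $V_{g-1}\le1\le R_{g-1}$. By \eqref{eq:parity}, it suffices to exclude two situations:
\[
\text{(A)}\quad\epsilon=-1,\ t\le-1;\qquad\qquad \text{(B)}\quad\epsilon=+1,\ t\ge2,\ t_{g-2}\ge1 .
\]

\smallskip\noindent\emph{Case 1: $\xi_i+\xi_j\le2g-2$ for some $i\ne j$.} Let $k$ be the third index, and put $u=\nabla_{\xi_i}\nabla_{\xi_j}G$. By \eqref{eq:G}, $u$ is periodic, its sum over a period is $\xi_i\xi_j>0$, and
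\[
u(-g-1)=u(-g)=0,\qquad u(1-g)=t .
\]
Up to sign, translation and an additive constant, $u$ is the counting function in Proposition \ref{prop:diff}(a).

If $[x_k]$ generates $\Z/p$, then any two values of $u$ differ by at most one. So $u$ takes values in $\{0,1\}$, which excludes (A) and (B).

Otherwise the counting function vanishes off a coset of a proper subgroup. Such a coset contains no two consecutive integers, so the additive constant is zero. Hence $u\ge0$, which excludes (A), and $u$ is never non-zero at two consecutive integers. In situation (B) it follows that $u(2-g)=0$. If $\xi_i,\xi_j\ge2$ then $u(2-g)=t_{g-2}\ge1$, so we may assume $\xi_i=1$. Sum $u$ along the progression $1-g,\,1-g+\xi_j,\dots$ up to its first term $s>g$. The sum telescopes to $\nabla_1G(s)-\nabla_1G(1-g-\xi_j)=1$. Thus $t\le1$, a contradiction.

\smallskip\noindent\emph{Case 2: $\xi_i+\xi_j>2g-2$ for all $i\ne j$.} By Proposition \ref{prop:box}, each box has at most one non-zero $n_i$, and its labels form a monotone progression from $s_0$ to $-s_0$ in $[1-g,g-1]$. Since $g-1$ is a label of some box, we may take $s_0=1-g$ after negating all labels if necessary. Each box then has exactly one non-zero $n_i$, and for this index $n_i\xi_i=2g-2$ and $[x_i]=\xi_i$.

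By Corollary \ref{cor:e}, we can number the legs so that
\[
b_1=b_2=1,\qquad a_1\le a_2,\qquad b_3=b\ge2,\qquad (b-1)\xi_3=2g-2\le (p-4)/2 .
\]
Then $p=a_3\Phi_3-ba_1a_2$. The expression $\kappa-2L=x_1+x_2+(2b-1-a_3)x_3$ cannot be a box, and $a_3$ is coprime to $b$. Therefore $a_3\ge2b+1$.

For any $i$, equation \eqref{eq:G} gives
\begin{equation}\label{eq:end}
\begin{split}
\epsilon\nabla_{\xi_i}f(-g)&=\frac{\xi_i(p-2g-\xi_i)}{2p},\\
\epsilon\nabla_{\xi_i}f(1-g)&=\frac{\xi_i(p-2g+2-\xi_i)}{2p}-t .
\end{split}
\end{equation}
Apply Proposition \ref{prop:diff}(b) to the second value, and to the difference of the two values. We find that (A) forces $\Phi_i>p$ for every $i$, while (B) forces $\Phi_i+\xi_i\ge p$ for every $i$.

Suppose that $a_1=2$ and $a_3<3b$. Then $\kappa-3L=2x_2+(3b-1-a_3)x_3$ is a box, so $a_3=3b-1$ and $\xi_2=g-1$. Hence $\xi_3>g-1$, which forces $b=2$ and $a_3=5$. Now $\Phi_2+\xi_2=g+2<p$, and both situations are excluded.

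Suppose that $a_1=2$ and $a_3>3b$. Then $p=(a_3-2b)\Phi_3-4b\ge(b+1)\Phi_3-4b$, so $\Phi_3\le4+(p-4)/3$. Hence $\Phi_3+\xi_3<p$, and again both are excluded.

We are left with $a_1\ge3$. Write $\Phi=\Phi_3$, $\xi=\xi_3$ and $\delta=p-\Phi$. Since $(a_1-3)(a_2-3)\ge0$,
\begin{equation}\label{eq:delta}
\delta\ge b(2\Phi-a_1a_2)=b(\Phi-a_1-a_2)\ge b(\Phi-9)/2 .
\end{equation}
This gives $\delta\ge0$ if $\Phi\ge9$, and $\delta\ge0$ also holds if $\Phi\le8$ because $p\ge8$. So (A) is excluded.

Assume (B). The integrality in Proposition \ref{prop:diff}(b) applies at $s_0=1-g$. With the lower bound there and \eqref{eq:end}, it gives
\[
\xi(p-b\xi)=(2m-1)p-\Phi\qquad\text{for some integer }m\ge t\ge2 .
\]
The upper bound at $-g$ becomes $(m-1)p\le\Phi+\xi<2p$. So $m=2$, and
\begin{equation}\label{eq:dioph}
(\xi-2)p=b\xi^2+\delta,\qquad 0\le\delta\le\xi .
\end{equation}
In particular $\xi>2$, and $p\ge8b$ because $\xi^2\ge8(\xi-2)$. Also \eqref{eq:delta} can be written as $(b+2)\delta\ge b(p-9)$. If $b\ge3$, then $\frac35(p-9)\le\delta\le\xi\le\frac14(p-4)$. This gives $p\le12$, contradicting $p\ge 8b$.

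So $b=2$, and $\xi=2g-2$ is even. Put $x=p-2\xi\ge4$ and $y=\xi-\delta\ge0$. Then $x+2y=p-2\delta\le9$, and \eqref{eq:dioph} becomes $(x-5)\xi=2x-y$. It follows that $x\ge6$ and that $y$ is even, so $y=0$. For $6\le x\le9$, the number $2x/(x-5)$ is an even integer only when $x=6$. Then $\xi=\delta=12$, $p=30$, and $(a_1-1)(a_2-1)=\Phi+1=19$. This is impossible with $a_1\ge3$.
\end{proof}

\section{The two orientations}\label{sec:orient}

We now apply Theorem \ref{thm:nemethi}(b) to the labels $g\le s\le p-g$, where $R_s=0$.

\subsection{The case $Y=Z$}

Suppose that $\epsilon=-1$. For a set $A$ of coordinates, write $\sigma(A)=\sum_{i\in A}\sigma_i$, and let $|\sigma|_1$ be the sum of all the $\sigma_i$. We identify $A$ with the vector that is $-1$ on $A$ and $+1$ elsewhere. Since $V_{g-1}=1$ and $V_g=V_{g+1}=0$, equation \eqref{eq:cm} shows that $|\sigma|_1=p-2g$ and that some $\sigma_i$ equals $1$. For $0\le m\le|\sigma|_1$, the \emph{slice}
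\[
Q_m=\{A:\sigma(A)=m\}
\]
is the set of shortest characteristic vectors with label $g+m$. Hence every slice is connected.

Let $k\ge1$ be the number of entries of $\sigma$ equal to $1$. We have $\sum\sigma_i(\sigma_i-2)=4g-p\le0$, and so
\begin{equation}\label{eq:ones}
\sum_{\sigma_i\ge3}\sigma_i(\sigma_i-2)\le k .
\end{equation}

\begin{proposition}\label{prop:k}
We have $k=1$.
\end{proposition}

\begin{proof}
Suppose that $k\ge2$. By \eqref{eq:ones}, every entry of $\sigma$ is at most $k$. So after any one entry is deleted, the subset sums of the others still fill an interval of integers. We will deduce that $R_{g-1}=0$, contrary to \eqref{hyp}.

Let $c$ be characteristic with label $g-1$, so that $c\cdot\sigma=|\sigma|_1+2$. Let $A$ be the set of its negative coordinates, and let $m=\sigma(A)$. Call a coordinate $j$ \emph{large} if $|c_j|\ge3$. Take a path in $Q_m$ starting at $A$, and apply the same moves to $c$. They preserve the norm of $c$ until one of them involves a large coordinate, and that move lowers the norm. So, by moves that never raise the norm, we can arrange that each large coordinate has the same sign in all members of $Q_m$.

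By the remark on subset sums, $c_j\ge3$ now implies $\sigma_j>m$, and $c_j\le-3$ implies $\sigma_j>|\sigma|_1-m$. Some $c_j$ is at least $3$, since $c\cdot\sigma>|\sigma|_1$. If also $c_i\le-3$, then $\sigma_i\le m<\sigma_j\le|\sigma|_1-m<\sigma_i$, which is absurd. Therefore
\[
\sum_{j\text{ large}}\tfrac12(c_j-1)\sigma_j=m+1
\]
with every term at least $m+1$. So there is exactly one large coordinate $j$, and $c_j=3$ and $\sigma(A)=\sigma_j-1$. Denote such a vector by $(j,A)$. These all have norm $n+9$, and by Theorem \ref{thm:nemethi}(b) it remains to show that they form a connected set.

For fixed $j$ they are connected, because $Q_{\sigma_j-1}$ is connected and none of its members contains $j$. To vary $j$, consider a move in $Q_{\sigma_j}$ from $\{j\}\cup O$ to $B\cup O'$. Here $\sigma$ vanishes on $O$ and $O'$ and is positive on $B$, and $j\notin B$. Choose $i\in B$ with $\sigma_i$ least. Choose a set $A'$ of $\sigma_i-1$ coordinates where $\sigma$ equals $1$. It is disjoint from $B\cup\{j\}$, since it is empty if $\sigma_i=1$. The reverse move then takes
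\[
\bigl(j,\ (B\setminus\{i\})\cup A'\cup O'\bigr)\qquad\text{to}\qquad(i,\ A'\cup O).
\]

Fix a coordinate $j_0$ with $\sigma_{j_0}=1$. Follow a path in $Q_{\sigma_j}$ from $\{j\}$ to a set that contains $j_0$ and on which $\sigma$ equals $1$. By the previous paragraph, the vectors with large coordinate $j$ are joined either to those with large coordinate $j_0$, or to those with a large coordinate $i$ such that $\sigma_i<\sigma_j$. Induction on $\sigma_j$ finishes the proof.
\end{proof}

The remaining possibility is excluded by Casson--Gordon signatures $\mathrm{cg}(Y,\psi)$. We use two instances of the surgery formula for these invariants; see \cite{CG78}, \cite[Section 3]{Gil81}, \cite[Section 6]{CF08} and \cite{Tof22}. If a character $\psi$ sends the meridian of $K$ to $\omega=e^{2\pi ij/p}$ with $0<j<p$, then
\begin{equation}\label{eq:cg1}
\mathrm{cg}(Y,\psi)=\sign_\omega(K)-1+2j(p-j)/p,
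\end{equation}
where $\sign_\omega$ is the Levine--Tristram signature. If $\psi$ sends the meridian of each vertex $v$ of the plumbing to $e^{2\pi i\theta_v}$ with $0<\theta_v<1$, and $\theta=\sum\theta_vv$, then
\begin{equation}\label{eq:cg2}
\mathrm{cg}(Z,\psi)=1+2|\theta|^2-2\,\theta\cdot\textstyle\sum_v v .
\end{equation}

\begin{proposition}\label{prop:neg}
The case $\epsilon=-1$ does not occur.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:k} and \eqref{eq:ones}, $\sigma=w+2y$, where $w$ is a basis vector of $\Z^{n+1}$ and $y$ is a sum of $g$ others. Thus $p=4g+1$. The slice $Q_2$ is connected, and the halved differences of its members span $\Lambda\cap y^\perp$. So all vertices but one, say $v_0$, are orthogonal to $y$. Since $y$ takes the value $1$ on some element of $\Lambda$, its projection is $\pm v_0^*$. Hence
\[
|v_0^*|^2=g-4g^2/p=g/p,\qquad [v_0^*]=\pm2g .
\]

The vertex $v_c$ is a unit vector in $\sigma^\perp$, so $v_0\ne v_c$. Suppose that $v_0$ lies on the third leg, so that $v_0^*$ maps to $b'x_3$ with $b'\le b_3$. By Proposition \ref{prop:box}, no box has $n_3\ge b'$. The box $\kappa-L$ then shows that $b'=b_3$, so $v_0$ is adjacent to $v_c$. If $\beta_1$ or $\beta_2$ exceeded $1/2$, then $\kappa-2L$ would give a box with $n_3=2b_3-1$. If both exceeded $1/3$, then $\kappa-3L$ would give one with $n_3=3b_3-1$. Therefore $\beta_1,\beta_2\le\frac12$ and $1-\beta_1-\beta_2\ge\frac16$.

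Write $v_0^*=\sum\lambda_vv$, and let $\lambda$ be the coefficient of $v_c$. The coefficients are positive and decrease outward along each leg. On the three legs they begin with $\beta_1\lambda$, $\beta_2\lambda$ and $g/p$. Pairing with $v_c$ gives
\[
\lambda=\frac{g}{p(1-\beta_1-\beta_2)}<\frac32 ,
\]
so all the other coefficients lie in $(0,1)$.

We claim that $\lambda\ne1$. Since $\lambda=v_0^*\cdot v_c^*=\beta_3/\ell$, the equation $\lambda=1$ would give $p=a_1a_2b_3$ and $g/p=\ell+\beta_3=2b_3/a_3$. Then $b_3$ divides both $p$ and $g$, so $b_3=1$ and $g\mid2p$. This forces $g=2$ and $a_1=a_2=3$, which is incompatible with $1-\beta_1-\beta_2=2/9$.

Let $\psi$ be the character of $\Lambda^*/\Lambda$ given by pairing with $v_0^*$. It sends the meridian of $K$ to $\omega=e^{\pm2\pi i\cdot2g/p}$, so \eqref{eq:cg1} gives
\[
\mathrm{cg}(Y,\psi)=\sign_\omega(K)-1+2g+2g/p .
\]
In \eqref{eq:cg2} we take $\theta=v_0^*$ if $\lambda<1$, and $\theta=v_0^*-v_c$ if $\lambda>1$. The results are $-1+2g/p$ and $-3+2g/p$ respectively. Either way, $\sign_\omega(K)\le-2g$. But $t_{g-1}=0$ by Lemma \ref{lem:top}, so a Seifert matrix of $K$ is S-equivalent to one of size at most $2g-2$. This is a contradiction.
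\end{proof}

\subsection{The case $Y=-Z$}

\begin{lemma}\label{lem:torus}
The knot $K$ is fibered. After renumbering, $a_3=p+a_1a_2$ and $Y\cong S^3_p(J)$, where $J=T(a_1,-a_2)$ has genus $g$. The meridians $\mu_K$ and $\mu_J$ can be oriented to be homologous in $Y$.
\end{lemma}

\begin{proof}
We have $\epsilon=+1$ by Proposition \ref{prop:neg}. By Lemma \ref{lem:top} and Proposition \ref{prop:embed}, every $V_s$ vanishes and $\Lambda=\Z w\oplus\Z^{n-1}$ with $|w|^2=p$. The shortest characteristic vectors with label $g$ share the same $w$-component, and their other coordinates are arbitrary signs. They form a connected set, so $n-1$ of the vertices span $\Z^{n-1}$. The remaining vertex $v_0$ has norm at least $p$.

On the $i$th leg, every vertex after the first has norm at most $b_i$, and $b_i\le2g-1$ by Proposition \ref{prop:box} and Corollary \ref{cor:e}. So $v_0$ is the first vertex of a leg, say the third. It is the whole leg, since the other vertices span a unimodular lattice. The rest of the graph is then a linear plumbing description of $S^3$, in which $v_0$ is attached along a regular fiber $T(a_1,a_2)$. Blowing down gives $Z=S^3_{-p}(T(a_1,a_2))$ with $p=a_3-a_1a_2$.

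Since $V_s(J)=0$ for all $s$, the $d$-invariants of $Y$ equal $((p-2s)^2-p)/4p$ for $0\le s\le p$ in both labelings. This value determines $s\in\Z/p$ up to sign. So the two affine labelings agree up to sign, and $[\mu_K]=\pm[\mu_J]$.

For a negative torus knot, the mapping cone formula \cite{OS08} gives $R_s=\sum_{s'\equiv s}t_{s'}(J)$. Here $t_{s'}(J)$ is positive exactly when $|s'|<g(J)$, and it equals $1$ at $s'=g(J)-1$. From $R_g=0$ and $R_{g-1}\ne0$, we get $g(J)=g$ and $R_{g-1}=1$. Thus $K$ is fibered by \eqref{eq:hfk}.
\end{proof}

\section{Twisted torsion and the monodromy}\label{sec:torsion}

We keep the notation of Lemma \ref{lem:torus}, with $a_1<a_2$. Put $A=a_1a_2$ and $\varphi=1-1/a_1-1/a_2$, so that $2g-1=A\varphi$. Since $g\ge2$ and $p\ge 4g=2(a_1-1)(a_2-1)$, we have
\begin{equation}\label{eq:num}
\varphi\ge\tfrac3{10},\qquad p\ge\tfrac45A,\qquad a_3=A+p\ge18 .
\end{equation}
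The base orbifold $\mathcal O=S^2(a_1,a_2,a_3)$ is hyperbolic, and its holonomy gives a representation $\pi_1(Y)\to PSL_2(\R)$. The Euler class of this representation is that of the plane field normal to the fibers, which is even because $Y$ is spin. So it lifts to $\rho\colon\pi_1(Y)\to SL_2(\R)$.

\subsection{The trace of the meridian}

Identify $H_1(Y)$ with $\Z/p$ using the common class of the two meridians. For $z^p=1$, let $\rho_z(\gamma)=z^{[\gamma]}\rho(\gamma)$. Let $\mathcal T(z)$ be the Reidemeister torsion of $(Y,\rho_z)$ with respect to a self-conjugate Euler structure \cite{Tur02}, taken to be zero if $\rho_z$ is not acyclic. There is no sign ambiguity, since $\rho_z$ has even dimension. Changing the Euler structure by $x\in H_1(Y)$ multiplies the torsion by $z^{2x}$, and two self-conjugate structures differ by a class with $2x=0$. So $\mathcal T$ does not depend on the choice.

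Let $K'$ be either $K$ or $J$, and let $D_{K'}(z)$ be its symmetrized twisted Alexander polynomial for $\rho$, which is the torsion of the knot exterior. Since $\rho$ is non-elementary, $D_{K'}$ is a Laurent polynomial. It satisfies $D_{K'}(z^{-1})=D_{K'}(z)$, its exponents lie in $[1-2g,2g-1]$, and it vanishes exactly where the exterior is not acyclic \cite{FK06,FKK12,DFJ12}. For $z^p=1$, multiplicativity of torsion gives
\begin{equation}\label{eq:glue}
\bigl(z+z^{-1}-\tr\rho(\mu_{K'})\bigr)\,\mathcal T(z)=D_{K'}(z).
\end{equation}
Indeed, the core of the surgery torus is homotopic to $\mu_{K'}$, and the first factor is $z^{-1}\det(z\rho(\mu_{K'})-1)$. By the duality theorem of \cite{FKK12}, the Euler structures giving these symmetric representatives on the two pieces glue to a self-conjugate one on $Y$. If the first factor vanishes, the peripheral torus is not acyclic. The dual of $\rho_z$ is its complex conjugate, so Poincar\'e duality shows that the exterior is not acyclic either, and both sides of \eqref{eq:glue} are zero.

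\begin{proposition}\label{prop:trace}
We have $\tr\rho(\mu_K)=\tr\rho(\mu_J)$. Consequently $\mu_K$ acts on $\HH^2$ as a rotation of order $a_3$.
\end{proposition}

\begin{proof}
The curve $\mu_J$ is homotopic to the singular fiber of order $a_3$, so it acts as a rotation of that order. Write $m_K$ and $m_J$ for the two traces, and suppose that they differ. Subtracting the two instances of \eqref{eq:glue} shows that $\mathcal T$ agrees at the $p$th roots of unity with
\[
Q=(D_K-D_J)/(m_J-m_K).
\]
So $(z+z^{-1}-m_J)Q-D_J$ is divisible by $z^p-1$. It is symmetric, and its exponents lie in $[-2g,2g]$. If $p>4g$, it must vanish. If $p=4g$, it is a constant multiple of the antisymmetric polynomial $z^{2g}-z^{-2g}$, and again it vanishes.

It follows that an eigenvalue $\zeta$ of $\rho(\mu_J)$ is a root of $D_J$. The regular fiber has linking number $\pm A$ with $J$ and is sent to $\pm1$ by $\rho$. Computing from the presentation $\langle u,v\mid u^{a_1}=v^{a_2}\rangle$ therefore shows that $D_J$ divides $(z^A\mp1)^2$. Thus $\zeta^{2A}=1$. But $\zeta^2$ has order $a_3>A$.
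\end{proof}

\subsection{A cone metric on the fiber}

Let $F$ be the fiber of $K$, and let $\widehat F$ be the closed surface obtained by collapsing $\partial F$ to a point $*$. In $\pi_1(Y)$ we have $[\partial F]=\mu_K^{\pm p}$, and $0<p<a_3$. So $\partial F$ acts as a non-trivial rotation about a lift of the third cone point. The following argument is in the spirit of Edmonds \cite{Edm79}.

\begin{proposition}\label{prop:cone}
The action of $\pi_1(F)$ on $\HH^2$ is the holonomy of a hyperbolic metric on $\widehat F$, pulled back from $\mathcal O$, which is smooth away from $*$ and has cone angle $\vartheta=2\pi A/a_3\le10\pi/9$ at $*$.
\end{proposition}

\begin{proof}
Choose an equivariant map $\widetilde F\to\HH^2$ that sends each boundary component to the fixed point of its stabilizer. It descends to a map $q\colon\widehat F\to\mathcal O$. Let $\Theta\subset\mathcal O$ be a theta graph whose complementary disks $D_1,D_2,D_3$ contain the three cone points. Make $q$ transverse to $\Theta$, so that $q^{-1}(\Theta)$ consists of a trivalent graph and some circles. Choose $q$ to minimize first the number of vertices and then the number of circles.

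An edge joining two vertices over the same vertex of $\Theta$ would allow us to cancel them. So we may assume that each component of the graph covers $\Theta$. Let $N$ be the total number of sheets, counted without sign. Call the components of $\widehat F\setminus q^{-1}(\Theta)$ faces, and call the face containing $*$ \emph{marked}. The fundamental group of a face over $D_i$, with $*$ removed, maps into a cyclic group of order $a_i$. Hence an unmarked face has degree divisible by $a_i$, while the marked face lies over $D_3$ and has degree not divisible by $a_3$. A disk face bounded by a circle would have degree zero. It would be unmarked and could be removed, so there is none.

The degree of $q$ is divisible by $a_1$ and $a_2$ but not by $a_3$. Thus $N\ge|\deg q|\ge A$. For $i=1,2$ there are at most $N/a_i$ disk faces over $D_i$. If there are $m$ disk faces over $D_3$, then
\[
1-A\varphi=\chi(\widehat F)\le-N+N/a_1+N/a_2+m,
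\]
that is, $(N-A)\varphi\le m-1$. If $m\ge2$, then $N\ge(m-1)a_3$ and so $N-A\ge(m-1)p$. This gives $p\varphi\le1$, contradicting \eqref{eq:num}.

Therefore $m=1$ and $N=|\deg q|=A$, and all components of the graph cover $\Theta$ with the same orientation. Equality in the count shows that, for $i=1,2$, every face over $D_i$ meeting the graph is a disk of degree $\pm a_i$. Since $A<a_3$, no unmarked face over $D_3$ meets the graph. The marked face is thus a disk of degree $\pm A$. The graph and these disks form a closed surface, which must be all of $\widehat F$. Coning over the boundary of each disk makes $q$ a branched covering without changing the representation, and we pull back the metric of $\mathcal O$. The bound on $\vartheta$ follows from \eqref{eq:num}.
\end{proof}

\begin{lemma}\label{lem:mono}
The monodromy $\phi$ of $K$ is not pseudo-Anosov.
\end{lemma}

\begin{proof}
The metric completion of the universal cover of $\widehat F\setminus\{*\}$ is a $\mathrm{CAT}(-1)$ complex with finitely many shapes \cite[Chapter II.5]{BrH99}. A non-peripheral essential simple closed curve $\gamma\subset F$ has an axis in this complex, and we write $|\gamma|$ for its translation length. The axis makes an angle of at least $\pi$ at each lift of $*$ that it meets.

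Each such angle is at most $\vartheta$. Otherwise the two directions of the axis would alternate with those of its translate by the peripheral element fixing that lift. The two axes meet nowhere else, so two lifts of $\gamma$ would cross essentially, which is impossible for a simple curve. It follows that $\gamma$ can be pushed off a fixed neighborhood of $*$ with its length bounded in terms of $|\gamma|$. So only finitely many isotopy classes of simple closed curves have $|\gamma|$ below any given bound.

Develop the axis into $\HH^2$. Its image is a broken geodesic whose corners lie over the third cone point, with angles at least $8\pi/9$. Let $\eta$ be the altitude of the $(a_1,a_2,a_3)$ triangle from its third vertex. Distinct lifts of that cone point are at least $2\eta$ apart, and
\[
\cosh\eta\ \ge\ \frac{\cos(\pi/a_2)}{\sin(\pi/a_3)}\ \ge\ \frac{1}{2\sin(\pi/18)}\ >\ 2 .
\]
Thus $\cosh\eta\,\sin(4\pi/9)>1$. So the perpendiculars to two adjacent segments, erected at distance $\eta$ from their common corner, are a definite positive distance apart. The broken geodesic is therefore a quasigeodesic with constants independent of $\gamma$. Hence $|\gamma|$ is at most a fixed multiple of the translation length of $\rho(\gamma)$.

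The curves $\phi^k(\gamma)$ are all conjugate in the knot group, so their images under $\rho$ have the same translation length. They therefore fall into finitely many isotopy classes, and a power of $\phi$ fixes $\gamma$.
\end{proof}

\subsection{Proof of the main theorem}\label{subsec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $S^3_r(K)$ be small Seifert with $r>4g-1$. This manifold is irreducible and contains no incompressible torus.

Suppose that $K$ is hyperbolic. A small Seifert surgery on a hyperbolic knot of genus one has $|r|\le3$ \cite[Theorem 1.5]{BGZ14}, so $g\ge2$. By Proposition \ref{prop:lam}, $r$ is an integer $p\ge4g$, and $K$ is not fibered with right-veering monodromy. Hence $R_{g-1}\ne0$ by Proposition \ref{prop:veer}, and \eqref{hyp} holds. Lemmas \ref{lem:torus} and \ref{lem:mono} show that $K$ is fibered with monodromy that is not pseudo-Anosov. This contradicts hyperbolicity.

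Suppose that $K$ is a satellite, lying in a solid torus with knotted core $K_0$. The companion torus compresses after surgery. The surgered solid torus is irreducible, since otherwise $r$ is a cabling slope \cite{Sch90} and $S^3_r(K)$ is reducible. So it is again a solid torus. By \cite{Gab89,Gab90,Gor83}, the pattern is then the closure of a braid
\[
(\sigma_b\cdots\sigma_1)(\sigma_{w-1}\cdots\sigma_1)^m,\qquad 0\le b\le w-2,\quad m\in\Z,
\]
and $|r-(wm+b)|\le1$. This braid is positive or negative, with $c=|m(w-1)+b|\ge|m|$ crossings. Hence $|r|\le c+|m|+1\le2c+1$. On the other hand $2g-1=w(2g(K_0)-1)+c\ge c+2$, so $|r|\le4g-5$, a contradiction.

Thus $K$ is a torus knot.
\end{proof}

\section{The situation for toroidal surgeries}\label{sec:toroidal}

Corollary \ref{cor:main} reduces Teragaito's conjecture to toroidal surgeries, about which we prove nothing here. Bounds for them are given in \cite{Ter03,IT03,EG19}. The toroidal slope $4$ of the figure-eight knot shows that $4g-1$ is not the right bound in that case.

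Theorem \ref{thm:main} also fails if four singular fibers are allowed. The genus two knot $T(2,3)\#T(2,3)$ has a Seifert fibered $12$-surgery with base $S^2(2,2,3,3)$. Our argument depends on having three fibers in Proposition \ref{prop:diff}(a), where the mixed difference of $f$ counts the terms of a single arithmetic progression.

\end{document}
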